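\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Osc}{\operatorname{Osc}}
\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{corollary}[stat]{Corollary}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[stat]{Remark}
\numberwithin{equation}{section}

\title{On the exponent identity for the KPZ equation\\ with long-range correlations in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the KPZ equation $\partial_t h=\frac12\partial_x^2h+\frac12(\partial_xh)^2+V$ on the line, where $V$ is a Gaussian field whose covariance decays like $|t|^{2\theta-1}|x|^{-\alpha}$. Memory in time destroys Galilean invariance, on which the usual relation between the scaling exponents rests. Medina, Hwa, Kardar, and Zhang predicted in 1989 the identity that takes its place: the variance $\sigma^2(t)$ and the correlation length $\ell(t)$ of the height should satisfy $\sigma^2(t)\ell^\alpha(t)\approx t^{1+2\theta}$. We prove this for $0<\alpha<2\theta<1$, without assuming that any exponent exists, and show that the associated polymer wanders on the scale $\ell(t)$. For every $\alpha\in(0,1]$, including noise of short range in space, we prove the identity between exponents whenever the growth exponent exceeds $\frac12$. We also show that the growth exponent is at most $\max\{\frac12,\frac{1+2\theta}{2+\alpha}\}$.
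\end{abstract}

\section{Introduction}

Consider the Kardar--Parisi--Zhang equation \cite{KPZ},
\[
\frac{\partial}{\partial t}h_t(x)=\frac12h_t''(x)+\frac12[h_t'(x)]^2+V_t(x),\qquad h_0\equiv0,\tag{KPZ}
\]
where $x\in\R$ and $V$ is a continuous centered Gaussian field with
\begin{equation}
\Cov(V_t(x),V_s(y))=\gamma(t-s)f(x-y),\qquad \gamma(t):=(1+|t|)^{2\theta-1}.
\end{equation}
The number $\theta\in(0,\frac12)$ measures the memory of the noise. Over long times $V$ resembles the derivative of a fractional Brownian motion of Hurst index
\[
H:=\theta+\tfrac12 .
\]
Our standing assumption is that $f$ is a nonnegative Lipschitz covariance function and that, for some $\alpha\in(0,1]$ and all $x\in\R$ and $R\ge1$,
\begin{equation}\label{f}
f(x)\le C(1+|x|)^{-\alpha},\qquad C^{-1}R^{1-\alpha}\le\int_0^Rf(y)\,\d y\le CR^{1-\alpha}.
\end{equation}
An example with $\alpha<1$ is $f(x)=(1+x^2)^{-\alpha/2}$. The value $\alpha=1$ describes noise of short range in space, such as $f(x)=\exp(-x^2)$.

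We work with the Hopf--Cole solution of (KPZ). By the Feynman--Kac formula and time reversal, for each fixed $t$ the process $h_t(\cdot)$ has the law of
\begin{equation}\label{FK}
x\mapsto\log\mathbf{E}_x\exp\left(\int_0^tV_u(B_u)\,\d u\right),
\end{equation}
where $B$ is a Brownian motion started at $x$ under $\mathbf E_x$. The \emph{free polymer} of length $t$ is Brownian motion from $0$, reweighted by the exponential in \eqref{FK}. We write $B_t^*:=\sup_{u\le t}|B_u|$ for its maximal displacement, and $\P$ for the joint law of noise and polymer. The fluctuation and the correlation length of the height are
\begin{equation}
\sigma(t):=\sqrt{\Var h_t(0)},\qquad
\ell(t):=\inf\left\{x>0:\ \Cov(h_t(0),h_t(x))\le\tfrac12\sigma^2(t)\right\}.
\end{equation}

One expects that $\sigma(t)\approx t^\chi$ and $\ell(t)\approx t^{1/z}$, so that the interface has roughness exponent $\zeta=z\chi$. Medina, Hwa, Kardar, and Zhang \cite{MHKZ} argued that the long-range part of the noise is not renormalized. When that part governs the fluctuations, their argument gives the exact identity
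\begin{equation}\label{MHKZ}
z(1+2\theta)=2\zeta+\alpha,\qquad\text{that is,}\qquad \sigma^2(t)\,\ell^\alpha(t)\approx t^{1+2\theta}.
\end{equation}

The background to this prediction is as follows.
\begin{enumerate}
\item[1.] Noise that is white in time is invariant under shears, and this leads to the relation $\chi=2/z-1$. For space-time white noise the exponents $\chi=\frac13$ and $z=\frac32$ are established in \cite{ACQ,BQS}. Lacoin \cite{Lacoin} gives bounds when the noise has long-range correlations in space. Chatterjee \cite{Chatterjee} proves the same relation in first-passage percolation, assuming that the exponents exist in a strong sense.
\item[2.] When $\theta>0$ there is no shear invariance, and the physics literature does not agree on the exponents. For $\alpha=1$, the analysis of \cite{MHKZ} has the values $(\frac13,\frac32)$ give way at $\theta=\frac16$. Other approximations and simulations produce other exponents, and the threshold $\frac14$ has also been proposed; see \cite{AL,KS,SC}.
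\item[3.] Rigorous work on noise with long memory concerns existence and moments \cite{HNS}, peaks at a fixed time \cite{Chen}, and the leading order of the free energy \cite{KMV}. For short memory and weak noise, see \cite{Parekh}. To our knowledge, the best available upper bound on $\sigma(t)$ for $\theta>0$ is $Ct^H$, which follows from the Poincar\'e inequality, and \eqref{MHKZ} has not been proved for any $\theta>0$.
\end{enumerate}

We obtain the following.
\begin{enumerate}
\item[$1'$.] If $\alpha<2\theta$, then \eqref{MHKZ} holds at all large times, up to a factor $t^{o(1)}$.
\item[$2'$.] For all $\alpha$ and $\theta$, the identity between exponents holds as soon as $\chi>\frac12$. For $\alpha=1$, the standard KPZ exponents are impossible when $\theta>\frac16$.
\item[$3'$.] For all $\alpha$ and $\theta$, we have $\chi\le\max\{\frac12,2H/(2+\alpha)\}$, which is strictly less than $H$.
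\end{enumerate}

Let us fix some notation. The symbols $c,C$ denote positive constants that may change from line to line, and $\|\cdot\|_p$ is the norm of $L^p(\P)$. For a finite measure $\nu$ on $\R$,
\[
\|\nu\|_f^2:=\iint f(x-y)\,\nu(\d x)\nu(\d y).
\]
This defines a seminorm, because $f$ is positive definite.

A large parameter $N$ ranges over a fixed sequence $\mathcal N$ that tends to infinity. Events hold \emph{with overwhelming probability} [w.o.p.] if their complements have probability $O(N^{-Q})$ for every $Q$, uniformly in the parameters under discussion. We write $X\prec Y$ if $|X|\le N^\epsilon Y$ w.o.p.\ for every $\epsilon>0$. A quantity is \emph{polynomial} if its absolute value is at most $N^K$, with $K$ fixed but arbitrary. Constants may depend on $K$.

Our free energies have the form $X=\log\int\exp(\int_IV_u(\omega_u)\,\d u)\,\nu(\d\omega)$, where $\nu$ is a finite measure on paths. The derivative of $X$ in a direction $\phi$ is the Gibbs average of $\int_I\phi_u(\omega_u)\,\d u$. Thus the Malliavin derivative satisfies $|\mathcal DX|\le C|I|$. We use Pisier's inequality \cite{Pisier} and Jensen's inequality, in the forms
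\begin{equation}\label{Pisier}
\|X-\E X\|_p\le C_p\big\||\mathcal DX|\big\|_p\quad(p\ge2),\qquad 0\le\E X-\log|\nu|\le C|I|^2 .
\end{equation}
The first of these holds for any Malliavin differentiable $X$. By \eqref{Pisier}, all free energies below have polynomial moments of every order. Bounds on them that hold w.o.p.\ therefore pass to expectations and to $L^p$ norms.

\section{Main results}

Our first result is the identity \eqref{MHKZ}, in a form that does not presuppose the existence of exponents.

\begin{theorem}\label{th:1}
Suppose that $\alpha<2\theta$. Then, as $t\to\infty$,
\begin{equation}\label{main}
\sigma^2(t)\,\ell^\alpha(t)=t^{1+2\theta+o(1)}.
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] $\|h_t(0)-\E h_t(0)\|_p\le\sigma(t)\,t^{o(1)}$ for every $p\ge2$;
\item[(ii)] $\P\{t^{-\epsilon}\ell(t)\le B_t^*\le t^\epsilon\ell(t)\}\to1$ for every $\epsilon>0$;
\item[(iii)] $\sigma(t)\,t^{-o(1)}\le\ell(t)\le t^{1+o(1)}$.
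\end{enumerate}
\end{theorem}

For general parameters, let $L(t)$ be the larger of $1$ and the smallest median of $B_t^*$. Define the growth and wandering exponents by
\begin{equation}
\chi:=\limsup_{t\to\infty}\frac{\log\sigma(t)}{\log t},\qquad
\xi:=\liminf_{t\to\infty}\frac{\log L(t)}{\log t}.
\end{equation}

\begin{theorem}\label{th:2}
For all $\theta\in(0,\frac12)$ and $\alpha\in(0,1]$, we have $\sigma^2(t)L^\alpha(t)\ge ct^{1+2\theta}$ for $t\ge1$, and
\begin{equation}\label{bounds}
\frac{1+2\theta-\alpha}{2}\le\chi\le\max\left\{\frac12,\frac{1+2\theta}{2+\alpha}\right\}.
\end{equation}
If $\chi>\frac12$, then
\begin{equation}\label{identity}
2\chi+\alpha\xi=1+2\theta .
\end{equation}
In that case, if $\log\ell(t)/\log t$ converges, then its limit is $\xi$.
\end{theorem}

\begin{corollary}
Let $\alpha=1$. Then $\chi<\frac23$ for every $\theta\in(0,\frac12)$. If $\theta>\frac16$, then the bounds $\sigma(t)\le t^{1/3+o(1)}$ and $L(t)\le t^{2/3+o(1)}$ cannot both hold.
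\end{corollary}

\begin{remark}
We do not compute $\chi$ and $\xi$ separately. When $\alpha\ge2\theta$, and in particular when $\alpha=1$, we do not decide whether $\chi>\frac12$, so \eqref{identity} remains conditional there. Some condition is to be expected, since \eqref{identity} should fail when the memory is too weak to affect the exponents. \qed
\end{remark}

The lower bound on $\sigma$ follows a standard argument of Wehr and Aizenman \cite{WA}. The substance of the theorems is the matching upper bound. The danger is that the polymer follows a narrow spatial column in which the noise stays favorable for a long time. We exclude this by splitting the noise into a fast and a slow part, and showing that the polymer remains spread out when the slow part is given.

Several ingredients have precedents. Conus, Joseph, Khoshnevisan, and Shiu \cite{CJKS} build a correlated noise from white noise and truncate its kernel in space to gain exact independence; we truncate in time. Averaging over translations, combined with hypercontractivity, is due to Benjamini, Kalai, and Schramm \cite{BKS}. Defining a length through mean deficits follows Alexander \cite{Alexander}, and working at record scales follows Basu, Sidoravicius, and Sly \cite{BSS}.

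\section{A splitting of the noise}\label{sec:noise}

\subsection{A construction of the noise}

Two integrations by parts give $\gamma(t)=\int_0^\infty(l-|t|)_+\gamma''(l)\,\d l$. Let $W$ be a centered Gaussian noise that is white in the pair $u<v$, with intensity $\gamma''(v-u)\,\d u\,\d v$, and has covariance $f$ in $x$. We may then realize $V$ as
\[
V_t(x)=W(\{(u,v):\ u\le t\le v\},x).
\]
Given $\tau\ge1$, put $T:=\tau\log N$. Write $V=U+S$, where the \emph{fast} noise $U$ comes from the pairs with $v-u\le T$ and the \emph{slow} noise $S$ from the others. These two fields are independent. The time covariance $\gamma_S$ of $S$ satisfies
\begin{equation}\label{gS}
0\le\gamma_S\le CT^{2H-2},\qquad\gamma_S(t)=\gamma(T)+(T-|t|)|\gamma'(T)|\quad\text{for }|t|\le T.
\end{equation}
Sorting the pairs according to $u\in[kT,(k+1)T)$ gives $U=\sum_kU^k$. The fields $U^k$ are independent, and $U^k$ vanishes outside the time interval $[kT,(k+2)T]$.

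\subsection{Conditioning on the slow noise}

\begin{lemma}\label{lem:slow}
Let $I$ be a time interval of length at most $\tau$, and let $X=X(V)\in[0,1]$ depend only on the restriction of $V$ to $I\times\R$.
\begin{enumerate}
\item[(i)] If $\E X\le\eta$, where $\eta\ge N^{-2}$, then $\E[X\mid S]\prec\eta$.
\item[(ii)] Let $\nu$ be an $S$-measurable finite measure with $\|\nu\|_f\le1$, and put $\phi:=\tau^{H-1}f*\nu$. Then for every $q>1$,
\[
\E[X(V+\phi)\mid S]\le C_q\,\E[X(V)\mid S]^{1/q}.
\]
In particular, an event determined by $V$ on $I\times\R$ that holds w.o.p.\ also holds w.o.p.\ for $V+\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The kernels $1$ and $\tau-|t-t'|$ are positive definite on $I$. By \eqref{gS}, $\gamma_S$ is their combination with coefficients $\gamma(T)+(T-\tau)|\gamma'(T)|$ and $|\gamma'(T)|$. The part of $V$ that comes from pairs with $v-u>\tau$ has the same form, with coefficients $\gamma(\tau)$ and $|\gamma'(\tau)|$. Hence, as quadratic forms on $I\times\R$, the covariance of $S$ is at most $\varkappa:=C(\log N)^{2H-2}$ times that of $V$.

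In other words, the projection from the Gaussian Hilbert space of $V|_{I\times\R}$ to that of $S$ has norm at most $\sqrt\varkappa$. Nelson's theorem \cite[Chapter 5]{Janson} then gives $\|\E[X\mid S]\|_p\le\|X\|_q$ whenever $1<q<p$ and $\varkappa\le(q-1)/(p-1)$. Since $\varkappa\to0$, this holds for any fixed $1<q<p$ and all large $N$. Now $\|X\|_q\le\eta^{1/q}$. Take $q$ close to $1$ and $p$ large, and apply Chebyshev's inequality.

(ii) The pairs $(u,v)$ with $I\subset[u,v]$ and $2\tau\le v-u\le4\tau$ belong to $U$, and have total intensity at least $c\tau^{2H-2}$. On $I\times\R$ they contribute an independent field that is constant in time. Its covariance is $f$ times that intensity. The Cameron--Martin norm of $\phi$ with respect to this field is at most $C$. Given $S$, the shift by $\phi$ therefore has a density whose moments are bounded by constants, and H\"older's inequality completes the proof.
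\end{proof}

\section{Moment and tail estimates}

\subsection{Two covariance bounds}

\begin{lemma}\label{lem:cov}
For all $t,R\ge1$ and $|x|\ge4R$,
\begin{align}
\sigma(t)&\ge c\,t^HR^{-\alpha/2}\,\P\{B_t^*\le R\},\label{lower}\\
\Cov(h_t(0),h_t(x))&\le Ct^{2H}|x|^{-\alpha}+Ct^2\,\P\{B_t^*>R\}.\label{upper}
\end{align}
\end{lemma}

\begin{proof}
Identify $h_t$ with \eqref{FK}, and let $Y:=\int_0^t\int_{-2R}^{2R}V_u(y)\,\d y\,\d u$. By \eqref{f}, $\Var Y\le Ct^{2H}R^{2-\alpha}$. The function $\psi_u(y):=\Cov(V_u(y),Y)$ is nonnegative, and is at least $ct^{2H-1}R^{1-\alpha}$ on $[0,t]\times[-R,R]$. Gaussian integration by parts gives
\[
\Cov(h_t(0),Y)=\E\int_0^t\psi_u(B_u)\,\d u\ge ct^{2H}R^{1-\alpha}\,\P\{B_t^*\le R\}.
\]
The Cauchy--Schwarz inequality now yields \eqref{lower}.

Next, the Gaussian covariance identity states that
\[
\Cov(h_t(0),h_t(x))=\int_0^1\E\int_0^t\!\!\int_0^t\gamma(u-v)f(B_u-B'_v)\,\d u\,\d v\,\d\vartheta .
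\]
Here $B$ and $B'$ are polymers from $0$ and from $x$, in two copies of $V$ that have correlation $\vartheta$. If neither moves by more than $R$, then $|B_u-B_v'|\ge|x|/2$ for all $u$ and $v$. This proves \eqref{upper}.
\end{proof}

\subsection{Crude bounds for point-to-point free energies}

Let $Z_{u,v}(x,y)$ be the Feynman--Kac kernel from $(u,x)$ to $(v,y)$. That is, it is the heat kernel times the Brownian-bridge expectation of $\exp\int_u^vV_w(B_w)\,\d w$. Define
\begin{equation}
\begin{gathered}
\lambda:=N^{-2}\sup_y\E\log Z_{0,N^2}(0,y),\qquad F_{u,v}(x,y):=\log Z_{u,v}(x,y)-\lambda(v-u),\\
F_{u,v}(x,\star):=\log\int\e^{F_{u,v}(x,y)}\,\d y,\qquad m(u,y):=\E F_{0,u}(0,y).
\end{gathered}
\end{equation}
Thus $h_t(\cdot)$ has the law of $F_{0,t}(\cdot,\star)+\lambda t$, and $m(u,y)=m(u,-y)$.

From now on, all points are polynomial and all times lie in $[0,N^2]$. A \emph{polymer} is either a free polymer or a point-to-point polymer, which is a reweighted bridge. When a statement is said to hold w.o.p.\ for all times, the times range over any deterministic set of polynomial cardinality.

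\begin{lemma}\label{lem:crude}
For every $K$ there is $K'$ such that the following hold w.o.p., for all $|x|,|y|,|z|\le N^K$ and all times $u<v<w$ at mutual distance at least $1$.
\begin{enumerate}
\item[(a)] $\big|F_{u,v}(x,y)+\frac{(y-x)^2}{2(v-u)}\big|\le C(v-u)\log N$.
\item[(b)] Given $V$, except with probability $\e^{-N}$, the polymer from $(u,x)$ to $(v,y)$ or $(v,\star)$ stays in $[-N^{K'},N^{K'}]$, and moves by at most $1$ in any time $N^{-K'}$.
\item[(c)] Moving a spatial argument of $F_{u,v}$ by at most $N^{-K'}$ changes its value by at most $C\log N$.
\item[(d)] $F_{u,w}(x,z)\ge F_{u,v}(x,y)+F_{v,w}(y,z)-C\log N$. The same holds with $z=\star$.
\end{enumerate}
Along any polymer, the following hold w.o.p.
\begin{enumerate}
\item[(e)] $F_{u,w}(B_u,B_w)\le F_{u,v}(B_u,B_v)+F_{v,w}(B_v,B_w)+\log^2N$.
\item[(f)] If $1\le v-u\le2$, then on $[u,v]$ the path stays within $\log^2N$ of its chord.
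\item[(g)] The free polymer of length $t\ge1$ satisfies $B_t^*\le t\log N$ and $F_{0,t}(0,B_t)\ge F_{0,t}(0,\star)-\log^2N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The supremum of $|V|$ over a unit square has a Gaussian tail. Hence, w.o.p., $|V_u(x)|\le\log(N+|x|)$ for all $u\in[0,N^2]$ and all $x\in\R$. We work on this event.

The supremum of a centered Brownian motion or bridge of duration $v-u$ has $L^p$ norm $O(\sqrt{p(v-u)})$. So, for $v-u\ge\frac12$ and $|j|\le2$, the Brownian expectation of $\exp(j\int_u^vV_w(B_w)\,\d w)$ is at most $N^{C(v-u)}$. This gives (a) for $\log Z$, also for durations in $[\frac12,1]$. By \eqref{Pisier}, the supremum that defines $\lambda$ may be restricted to $|y|\le N^4$. Therefore $|\lambda|\le C\log N$, and (a) follows.

The same bound shows that the density of the polymer with respect to its Brownian reference measure has $L^2$ norm at most $N^{C(v-u)}$. The Cauchy--Schwarz inequality and Brownian tail bounds then give (b) and the first claim of (g). They also give (f), after we condition on $B_u$ and $B_v$.

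For (c), use the Chapman--Kolmogorov identity at time $u+\frac12$. By (b), at least half of the integral comes from a polynomial range of intermediate points. On that range, (a) shows that moving $x$ by $N^{-K'}$ changes the logarithm of the first factor by at most $C\log N$, provided that $K'$ is large. The argument for $y$ is symmetric. For (d), restrict the Chapman--Kolmogorov integral to an interval of length $N^{-K'}$ about $y$, and use (c).

Finally, given $V$, $B_u$, and $B_w$, the density of $B_v$ at $y$ is
\[
\exp\{F_{u,v}(B_u,y)+F_{v,w}(y,B_w)-F_{u,w}(B_u,B_w)\}.
\]
The chance that $B_v$ falls at a point of $[-N^{K'},N^{K'}]$ where this density is below $\exp(-\log^2N)$ is at most $2N^{K'}\exp(-\log^2N)$. This proves (e). The second claim of (g) is proved in the same way.
\end{proof}

We use three consequences without further comment. First, (a), (c), and (d) pass to the mean $m$. Second, by (c) and a union bound over a net, a bound that holds w.o.p.\ for each choice of endpoints holds w.o.p.\ for all of them at once, up to $C\log N$. Third, by (b), intermediate points in a Chapman--Kolmogorov integral may be restricted to a polynomial range, at the cost of a factor $2$.

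\subsection{The fluctuation profile}

For $a\in[0,1]$, let $G(a)$ be the smallest $g\ge0$ such that
\begin{equation}\label{G}
F_{0,u}(0,y)-m(u,y)\prec N^g\quad\text{uniformly for $1\le u\le N^a$ and polynomial $y$}.
\end{equation}
The function $G$ depends on the sequence $\mathcal N$. It is nondecreasing, and $G(a)\le a$ by \eqref{Pisier}.

\begin{lemma}\label{lem:G}
Let $a\in(0,1]$.
\begin{enumerate}
\item[(i)] Uniformly for $1\le u\le N^2$,
\[
F_{0,u}(0,y)-m(u,y)\prec(1+uN^{-a})N^{G(a)}.
\]
In particular, $G$ is $1$-Lipschitz.
\item[(ii)] Uniformly for $1\le u\le N^a$,
\[
m(u,y)\le C\log N,\qquad m(u,0)\ge-N^{G(a)+o(1)},\qquad F_{0,u}(0,\star)\prec N^{G(a)}.
\]
In particular, $\sigma(N^a)\le N^{G(a)+o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Divide $[0,u]$ into $k\le1+uN^{-a}$ equal intervals, of length in $[1,N^a]$. In the Chapman--Kolmogorov integral, replace the free energy of each interval by its mean. By stationarity and \eqref{G}, the logarithm changes by an amount that is $\prec kN^{G(a)}$. The result of the replacement is deterministic, which proves (i).

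(ii) Write $N^2=ku+u'$ with $u\le u'<2u$, so that $k\ge u/2$. By the choice of $\lambda$, we have $\sup_ym(N^2,y)=0$. Parts (a) and (d) of Lemma \ref{lem:crude} give
\[
0\ge m(N^2,ky)\ge k\,m(u,y)-C(k+u)\log N,
\]
which is the first claim. In the other direction, the replacement used in (i) gives
\[
0=\sup_ym(N^2,y)\le k\Big(\sup_ym(u,y)+N^{G(a)+o(1)}\Big)+Cu\log N .
\]
Hence $\sup_ym(u,y)\ge-N^{G(a)+o(1)}$. For $u\ge2$, symmetry and (d) give $m(u,0)\ge2m(u/2,y)-C\log N$, and the second claim follows. For $u\le2$ it follows from (a). Finally, up to $C\log N$, the variable $F_{0,u}(0,\star)$ lies between $F_{0,u}(0,0)$ and the supremum of $F_{0,u}(0,y)$ over a polynomial range.
\end{proof}

\section{Localization of the polymer}\label{sec:loc}

Throughout this section we fix $0<\mu<b<1$, and put
\begin{equation}\label{sD}
s:=N^b,\qquad D:=N^{G(b)+\mu}.
\end{equation}
The tolerance $D$ is thus somewhat larger than the fluctuations over a time $s$. Call $y\ge0$ \emph{cheap} if $m(u,y)\ge-D$ for some $u\in[1,s/2]$. Let $2r$ be the infimum of the numbers that are not cheap.

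Lemma \ref{lem:crude}(a), with $u=1\vee y$, shows that every $y\le(s\wedge D)/\log^2N$ is cheap. By \eqref{Pisier}, no $y\ge N^2$ is cheap. Since $D\le sN^\mu$ and $\mu<b$, for large $N$ we have
\begin{equation}\label{r}
\sqrt D\le\frac{s\wedge D}{\log^3N}\le r\le N^2 .
\end{equation}
Fix a number $r'\in[2r,3r]$ that is not cheap.

\begin{lemma}\label{lem:r}
The following hold w.o.p., for all points $x,y$ and all times with $1\le v-u\le N$.
\begin{enumerate}
\item[(i)] Both $|F_{u,v}(x,y)-m(v-u,y-x)|$ and $F_{u,v}(x,y)$ are at most $o(D)\,(1+(v-u)/s)$.
\item[(ii)] If $v-u\ge s$ and $|y-x|\le r$, then $F_{u,v}(x,y)\ge-3D(v-u)/s$.
\item[(iii)] If $v-u\le s/3$ and $r'\le|y-x|\le r'+\sqrt D$, then $F_{u,v}(x,y)\le-D/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{lem:G}. It then suffices to treat the means in (ii) and (iii).

Let $|y|\le r$ and $s\le u\le2s$. Since $|y|$ is cheap, $m(u_0,y)\ge-D$ for some $u_0\le s/2$. Spend the remaining time at a fixed point, which costs $o(D)$ by Lemma \ref{lem:G}(ii). This gives $m(u,y)\ge-D-o(D)$. Divide a longer time $u$ into $\lfloor u/s\rfloor$ equal parts to obtain $m(u,y)\ge-2Du/s$. This proves (ii).

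If $u\le s/3$ and $r'\le y\le r'+\sqrt D$, then
\[
-D>m(u+1,r')\ge m(u,y)+m(1,r'-y)-C\log N\ge m(u,y)-\tfrac12D-C\log N .
\]
This proves (iii).
\end{proof}

Thus a move by $r$ in time $s$ costs $O(D)$, while a quick move by $r'$ costs at least $D/3$. The next lemma counts such moves. We write $\Osc_{[u,v]}B$ for the length of the range of $B$ on $[u,v]$.

\begin{lemma}\label{lem:osc}
Along any polymer of length at most $N$, w.o.p., for all times with $v-u\ge s$,
\begin{equation}\label{osc}
\Osc_{[u,v]}B\le Cr\left(\frac{v-u}{s}+\frac{[F_{u,v}(B_u,B_v)]^-}{D}\right).
\end{equation}
In particular, if $|B_u-B_v|\le r$, then $\Osc_{[u,v]}B\le Cr(v-u)/s$.
\end{lemma}

\begin{proof}
Divide $[u,v]$ into steps of equal duration in $[1,2]$. Call a step \emph{long} if its displacement $\Delta$ satisfies $|\Delta|>\sqrt D$. Each long step forms a segment by itself. Group the other steps into segments from left to right. Close a segment as soon as its displacement reaches $r'$ in absolute value, or its duration reaches $s/4$, or the next step is long, or no step is left.

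Let $k$ be the number of segments closed for the first reason, and let $\Sigma:=\sum\Delta^2/D$, summed over the long steps. There are at most $\Sigma$ long steps. Hence there are at most $k+2\Sigma+4(v-u)/s+1$ segments in all.

Consider the free energy between the endpoints of a segment. It is at most $-\Delta^2/5$ for a long step, by Lemma \ref{lem:crude}(a). It is at most $-D/3$ for each of the $k$ segments above, and at most $o(D)$ for any other segment, by Lemma \ref{lem:r}. Repeated use of Lemma \ref{lem:crude}(e) gives
\[
F_{u,v}(B_u,B_v)\le-\frac{kD}{3}-\frac{\Sigma D}{5}+o(D)\left(k+\Sigma+\frac{v-u}{s}\right).
\]
Therefore $k+\Sigma$ is at most a constant times the bracket in \eqref{osc}.

By \eqref{r} and Lemma \ref{lem:crude}(f), the path oscillates by at most $Cr$ on a segment that is not a long step. On a long step it oscillates by at most $C|\Delta|\le Cr\Delta^2/D$. Summing proves \eqref{osc}. The last assertion follows from Lemma \ref{lem:r}(ii).
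\end{proof}

\begin{corollary}\label{co:free}
Uniformly for $2s\le t\le N$:
\begin{enumerate}
\item[(i)] the free polymer of length $t$ satisfies $B_t^*\le Crt/s$ w.o.p.;
\item[(ii)] $\E|h_t(x)-h_t(0)|\le CD$ for all $|x|\le r$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{lem:crude}(c,g) and Lemma \ref{lem:r}(ii), w.o.p.,
\[
F_{0,t}(0,B_t)\ge F_{0,t}(0,0)-2\log^2N\ge-4Dt/s .
\]
So (i) follows from \eqref{osc}.

For (ii), let $X:=F_{0,t}(x,\star)-F_{s,t}(0,\star)$. By Lemma \ref{lem:crude}(d) and Lemma \ref{lem:r}(ii), $X\ge-4D$ w.o.p. By stationarity,
\[
\E X=\E\left[F_{0,t}(0,\star)-F_{0,t-s}(0,\star)\right].
\]
The difference on the right is w.o.p.\ at most $1+\sup_yF_{t-s,t}(y,\star)$, where $y$ runs over a polynomial range. This is $o(D)$ by Lemma \ref{lem:G}(ii). Hence $\E|X|\le CD$. Apply this at $x$ and at $0$.
\end{proof}

\section{A recursive inequality}\label{sec:rec}

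Fix $a\in(0,1]$, $A\ge1$, and $\mu>0$ such that $b:=a-(A+1)\mu>\mu$. Let $s$, $D$, and $r$ be as in Section \ref{sec:loc}, and put
\begin{equation}\label{scales}
t:=N^a,\qquad M:=N^\mu,\qquad n:=N^{A\mu},\qquad\tau:=2ns=2t/M .
\end{equation}
Split the noise as in Section \ref{sec:noise}, with this $\tau$.

\begin{proposition}\label{pr:rec}
Uniformly for $1\le t'\le t$ and polynomial $y$,
\begin{equation}\label{rec}
F_{0,t'}(0,y)-m(t',y)\prec M^{1/2}N^{G(a-\mu)}+Mn^{1/2}D+Mn^7t^Hr^{-\alpha/2}.
\end{equation}
\end{proposition}

For $t'<s$ this follows from the definition of $D$, so assume that $t'\ge s$. Let $B$ be the polymer from $(0,0)$ to $(t',y)$. Divide $[0,t']$ into equal intervals $I_j$ of length in $[s,2s]$. Group these into at most $CM$ \emph{blocks}, each made of at most $n$ consecutive intervals.

Until the end of \S\ref{sec:occ} we consider one block $I$; its length is at most $\tau$. Let $\mathbf T$ be a deterministic grid of times in $I$, of polynomial cardinality, that contains the endpoints of the $I_j$. We take it so fine that Lemma \ref{lem:crude}(b) applies between neighboring grid points. Finally, put $\delta:=r/20$.

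\subsection{A decomposition of the path}

Let $R_j:=B(I_j)$ be the range of the path on $I_j$. Each $R_j$ is an interval, and $R_j$ meets $R_{j+1}$. We need the following terms.
\begin{itemize}
\item An index $j$ is \emph{fast} if $|R_j|>n^2r$. A \emph{run} is a maximal string of consecutive indices in the block, none of which is fast.
\item An index $j$ is a \emph{pause} if $j-1$, $j$, $j+1$ lie in one run and $\operatorname{dist}(R_{j-1},R_{j+1})\le4\delta$.
\item Suppose that the first and last pauses of a run are $k$ and $l$, and that $l\ge k+4$. Then $I_{k+2}\cup\dots\cup I_{l-2}$ is the \emph{core} of that run.
\item The \emph{pieces} of $I$ are the cores and the intervals $I_j$ that lie in no core.
\end{itemize}
There are at most $n$ pieces. For a piece $P$, let $J(P)$ be the smallest closed interval with endpoints in $\delta\Z$ that contains the $\delta$-neighborhood of $B(P)$.

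\begin{lemma}\label{lem:nine}
W.o.p., every point of $\R$ belongs to $J(P)$ for at most nine pieces $P$.
\end{lemma}

\begin{proof}
It suffices to show that an interval $\Lambda$ of length $4\delta$ meets $B(P)$ for at most nine pieces.

First consider a string of consecutive indices in a run, with no pause in its interior. For each interior $j$, the range $R_{j+1}$ lies at distance more than $4\delta$ to one side of $R_{j-1}$. This side does not depend on $j$. Indeed, suppose that $R_{j+1}$ is to the right of $R_{j-1}$ and $R_{j+2}$ is to the left of $R_j$. Then
\[
\max R_{j+2}<\min R_j\le\max R_{j-1}<\min R_{j+1},
\]
which is impossible because $R_{j+1}$ meets $R_{j+2}$. The opposite case is symmetric. So the ranges with even index are ordered and more than $4\delta$ apart, and the same holds for odd index. At most two ranges of the string meet $\Lambda$.

Now let $j_0$ and $j_1$ be the first and last indices whose ranges meet $\Lambda$. We may assume that $j_1\ge j_0+2$. There are grid times $u\in I_{j_0}$ and $v\in I_{j_1}$ with $|B_u-B_v|\le4\delta+2\le r$. By Lemma \ref{lem:osc}, the path oscillates by at most $Cnr<n^2r$ between them. Hence all indices strictly between $j_0$ and $j_1$ lie in one run.

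In that run, at most two ranges up to the first pause meet $\Lambda$, and at most two from the last pause on. [If there is no pause, at most two meet $\Lambda$ in all.] At most three pieces lie strictly between the first and last pauses. Together with the pieces that contain $I_{j_0}$ and $I_{j_1}$, this makes nine.
\end{proof}

\subsection{The occupation measure, given the slow noise}\label{sec:occ}

Define an $S$-measurable measure of total mass at most $\tau$ by
\[
\rho(\cdot):=\E\left[\int_I\mathbf 1\{B_u\in\cdot\}\,\d u\ \Big|\ S\right].
\]

\begin{lemma}\label{lem:occ}
We have $\tau^{H-1}\|\rho\|_f\prec n^{1/2}D+n^7\tau^Hr^{-\alpha/2}$.
\end{lemma}

\begin{proof}
Let $J$ range over the closed intervals with polynomial endpoints in $\delta\Z$. Write $\rho_J$ for the restriction of $\rho$ to $J$, and put
\[
\phi_J:=\tau^{H-1}\,\frac{f*\rho_J}{\|\rho_J\|_f}\ \ge0,
\]
with $\phi_J:=0$ if $\rho_J=0$. A superscript $J$ will indicate that $V$ is replaced by $V+\phi_J$. Lemma \ref{lem:slow}(ii) applies to each $\phi_J$.

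Let $u,v\in\mathbf T$ with $v-u\ge1$. Given $W$, $B_u$, and $B_v$, the expectation of $\exp\int_u^v\phi_J(B_w)\,\d w$ equals $\exp(F^J_{u,v}-F_{u,v})$, evaluated at $(B_u,B_v)$. By Markov's inequality, w.o.p.\ for all such $u,v$ and all $J$,
\begin{equation}\label{overlap}
\int_u^v\phi_J(B_w)\,\d w\le F^J_{u,v}(B_u,B_v)-F_{u,v}(B_u,B_v)+\log^2N .
\end{equation}

\emph{Step 1: single intervals.} Take $[u,v]=I_j$. By Lemmas \ref{lem:r}(i) and \ref{lem:slow}(ii), both free energies in \eqref{overlap} are within $o(D)$ of the same value of $m$. Thus, w.o.p.,
\begin{equation}\label{single}
\int_{I_j}\phi_J(B_w)\,\d w\le D .
\end{equation}

\emph{Step 2: cores.} For indices $l\ge k+4$ and points $x_0,y_0\in\delta\Z$, write $\iota=(k,l,x_0,y_0)$ and define
\[
\Psi_\iota:=\frac1\delta\int_0^\delta\log\Bigg(\sum_{\substack{v\in I_{k+1}\cap\mathbf T\\ u\in I_{l-1}\cap\mathbf T}}\ \iint\limits_{\substack{|x-x_0-z|\le3\delta\\ |x'-y_0-z|\le3\delta}}\e^{F_{v,u}(x,x')}\,\d x\,\d x'\Bigg)\d z .
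\]
This is a free energy with flexible endpoints, averaged over translations.

Let $P$ be a core, with first and last pauses $k$ and $l$. Choose grid times
\[
u_1\in I_{k-1},\quad v_1\in I_{k+1},\quad u_2\in I_{l-1},\quad v_2\in I_{l+1}
\]
with $|B_{u_i}-B_{v_i}|\le4\delta+2$ for $i=1,2$. Choose $x_0,y_0\in\delta\Z$ within $\delta$ of $B_{v_1}$ and $B_{u_2}$, respectively.

For every $z$, the pair $(B_{v_1},B_{u_2})$ lies in the domain of integration, at distance at least $\delta$ from its boundary. Lemma \ref{lem:crude}(c), applied to $V+\phi_J$, gives
\begin{equation}\label{Psi1}
\Psi_\iota^J\ge F^J_{v_1,u_2}(B_{v_1},B_{u_2})-C\log N .
\end{equation}

Conversely, the two pauses leave time to connect the polymer to any path counted in $\Psi_\iota$. For all $v,u,x,x'$ that occur in $\Psi_\iota$, we have $|x-B_{u_1}|\le r$ and $|x'-B_{v_2}|\le r$. Also, $v-u_1$ and $v_2-u$ lie in $[s,6s]$. Lemmas \ref{lem:crude}(d) and \ref{lem:r}(ii) give the first inequality below, and Lemmas \ref{lem:crude}(e) and \ref{lem:r}(i) give the second:
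\[
F_{v,u}(x,x')\le F_{u_1,v_2}(B_{u_1},B_{v_2})+CD\le F_{v_1,u_2}(B_{v_1},B_{u_2})+C'D .
\]
Hence $\Psi_\iota\le F_{v_1,u_2}(B_{v_1},B_{u_2})+CD$. Combine this with \eqref{overlap} and \eqref{Psi1}, and note that $P\subset[v_1,u_2]$. We find that, w.o.p.,
\begin{equation}\label{core}
\int_P\phi_J(B_w)\,\d w\le CD+(\Psi^J_\iota-\Psi_\iota).
\end{equation}

Call a pair $(J,\iota)$ \emph{admissible} if $J\cup\{x_0,y_0\}$ has diameter at most $2n^3r$. The range of a run has length at most $n^3r$, so $(J(P),\iota)$ is admissible. A given point of $\R$ belongs to $J$ for at most $Cn^{14}$ admissible pairs, since each of the four grid points has at most $Cn^3$ positions and each of the two indices has at most $n$.

\emph{Step 3: the effect of $\phi_J$ on $\Psi_\iota$.} Differentiation in the potential gives
\[
\Psi^J_\iota-\Psi_\iota=\int_0^1\!\int\phi_J\,\d\pi^\vartheta\,\d\vartheta\ \ge0 .
\]
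Here $\pi^\vartheta$ is the average over $z$ of the mean occupation measure of the Gibbs measure in $\Psi_\iota$, with potential $V+\vartheta\phi_J$. Its total mass is at most $\tau$.

By spatial stationarity, $\E\pi^0$ is the convolution of a measure of mass at most $\tau$ with the uniform law on $[0,\delta]$. So $\E\pi^0([j,j+1])\le\tau/\delta$ for every integer $j$. Apply both parts of Lemma \ref{lem:slow} to $X=\pi^0([j,j+1])/\tau$, with $q$ close to $1$. This gives
\[
\sup_{\vartheta\in[0,1]}\E\left[\pi^\vartheta([j,j+1])\mid S\right]\prec\tau/r,
\]
simultaneously for all polynomial $j$, $J$, and $\iota$. We use this within distance $r$ of a point $x$, and use the total mass beyond that distance. By \eqref{f}, we obtain $\E[(f*\pi^\vartheta)(x)\mid S]\prec\tau r^{-\alpha}$, simultaneously for all polynomial $x$. Integration against $\rho_J(\d x)$ yields
\begin{equation}\label{effect}
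\tau^{1-H}\|\rho_J\|_f\,\E\left[\Psi^J_\iota-\Psi_\iota\mid S\right]\prec\tau r^{-\alpha}\rho(J).
\end{equation}

\emph{Step 4: summation.} By the definition of $\rho$,
\[
\|\rho\|_f^2=\E\left[\int_I(f*\rho)(B_w)\,\d w\ \Big|\ S\right].
\]
The integral is at most $f(0)\tau^2$. Hence, w.o.p., the failure of the events used above contributes at most $1$ to this conditional expectation.

If $w$ belongs to the piece $P$, then $B_w$ is at distance at least $\delta$ from the complement of $J(P)$. Therefore,
\[
(f*\rho)(B_w)\le C\tau r^{-\alpha}+\tau^{1-H}\|\rho_{J(P)}\|_f\,\phi_{J(P)}(B_w).
\]
Since $f\ge0$, Lemma \ref{lem:nine} gives $\sum_P\|\rho_{J(P)}\|_f^2\le9\|\rho\|_f^2$. Thus $\sum_P\|\rho_{J(P)}\|_f\le3n^{1/2}\|\rho\|_f$. Now insert \eqref{single} and \eqref{core}, and bound the sum over cores by the sum over all admissible pairs. W.o.p.,
\[
\|\rho\|_f^2\le1+C\tau^2r^{-\alpha}+C\tau^{1-H}n^{1/2}D\|\rho\|_f
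+\sum_{(J,\iota)}\tau^{1-H}\|\rho_J\|_f\,\E\left[\Psi^J_\iota-\Psi_\iota\mid S\right].
\]
By \eqref{effect} and the count in Step 2, the last sum is $\prec n^{14}\tau^2r^{-\alpha}$. Solving the quadratic inequality for $\|\rho\|_f$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{pr:rec}}

Write $F:=F_{0,t'}(0,y)$ and $\Gamma:=\E[F\mid S]$, and fix $p\ge2$. We bound $F-\Gamma$ and $\Gamma-\E\Gamma$ in turn.

At most $CM$ of the fields $U^k$ affect $F$. Let $F^{(k)}$ be the value of $F$ after $U^k$ is resampled. The old and the new potential both have the law of $V$. They agree on $[0,t']$ outside a window $[u,v]$ with $1\le v-u\le2T$. Apply Lemma \ref{lem:G}(i), at the scale $N^{a-\mu}$, to each potential. It shows that the two versions of $F_{u,v}$ differ by an amount $\prec N^{G(a-\mu)}$, for all polynomial endpoints at once. The Chapman--Kolmogorov identity then gives $\|F-F^{(k)}\|_p\le N^{G(a-\mu)+o(1)}$.

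Reveal $S$ first, and then the $U^k$ one at a time. The $k$th martingale difference is a conditional expectation of $F-F^{(k)}$. Burkholder's inequality yields
\begin{equation}\label{fast}
\|F-\Gamma\|_p\le M^{1/2}N^{G(a-\mu)+o(1)}.
\end{equation}

Next, regard $\Gamma$ as a function of $S$. Let $B$ and $B'$ be copies of the polymer that are independent given $S$. Then, by \eqref{gS} and $f\ge0$,
\[
|\mathcal D\Gamma|^2=\E\left[\int_0^{t'}\!\!\int_0^{t'}\gamma_S(u-v)f(B_u-B'_v)\,\d u\,\d v\ \Big|\ S\right]
\le CT^{2H-2}\Big\|\sum_I\rho^I\Big\|_f^2,
\]
where $\rho^I$ is the measure $\rho$ of the block $I$. There are at most $CM$ blocks, and $T\ge\tau$. The triangle inequality, Lemma \ref{lem:occ}, and \eqref{Pisier} give
\begin{equation}\label{slow}
\|\Gamma-\E\Gamma\|_p\le N^{o(1)}M\left(n^{1/2}D+n^7t^Hr^{-\alpha/2}\right).
\end{equation}
Since $p$ is arbitrary, \eqref{fast} and \eqref{slow} imply \eqref{rec}. \qed

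\section{Proof of Theorem \ref{th:1}}

\subsection{Record scales}

Let $\kappa\in(\frac12,1)$. We say that $a\in(0,1]$ is a \emph{$\kappa$-record} if
\[
G(b)\le G(a)-\kappa(a-b)\qquad\text{for all }b\in[0,a].
\]
At such a scale the first two terms of \eqref{rec} cannot account for the fluctuations. The next result makes this precise. It holds for all $\alpha\in(0,1]$.

\begin{proposition}\label{pr:record}
Let $a$ be a $\kappa$-record, and put $t:=N^a$ and $\beta:=2(Ha-G(a))/\alpha$. Then $\beta\ge G(a)$, and there is a subsequence of $\mathcal N$ along which:
\begin{enumerate}
\item[(i)] for $t\le t'\le N$, the free polymer of length $t'$ satisfies $B^*_{t'}\prec N^\beta t'/t$;
\item[(ii)] $\sigma(t)=N^{G(a)+o(1)}$;
\item[(iii)] $\ell(t)=N^{\beta+o(1)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the parameters of Section \ref{sec:rec}, with $A:=3/(\kappa-\frac12)$ and with $\mu$ small. In this proof, constants in exponents do not depend on $\mu$. The record property gives
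\begin{equation}\label{small}
M^{1/2}N^{G(a-\mu)}\le N^{G(a)-(\kappa-\frac12)\mu},\qquad Mn^{1/2}D\le N^{G(a)-\mu}.
\end{equation}
Suppose that the third term of \eqref{rec} were at most $N^{G(a)-\mu}$ for all large $N\in\mathcal N$. Then \eqref{rec} would contradict the minimality of $G(a)$, which is at least $\kappa a>0$. Therefore,
\begin{equation}\label{rupper}
r\le N^{\beta+C\mu}\qquad\text{for infinitely many }N\in\mathcal N .
\end{equation}
On the other hand, $r\ge N^{G(a)-C\mu}$ by \eqref{r}, because $G$ is $1$-Lipschitz and $G(a)\le a$. Let $\mu\downarrow0$ to see that $\beta\ge G(a)$.

For the values of $N$ in \eqref{rupper}, Corollary \ref{co:free}(i) gives $B^*_{t'}\le N^{\beta+C\mu}t'/t$ w.o.p. Let $\mu_k\downarrow0$. Choose $N_k$ among the values in \eqref{rupper} for $\mu_k$, so large that this bound fails with probability at most $N_k^{-k}$, for every $t'\in[t,N_k]$. Along $\{N_k\}$ we have (i), and we work along this subsequence from now on.

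By (i) and \eqref{lower}, $\sigma(t)\ge N^{Ha-\alpha\beta/2-o(1)}=N^{G(a)-o(1)}$. Lemma \ref{lem:G}(ii) is the reverse bound. This proves (ii).

Next let $\epsilon>0$, and apply \eqref{upper} with $x=4R=N^{\beta+\epsilon}$. By (i), the covariance is at most $CN^{2G(a)-\alpha\epsilon}+o(1)$, which is $o(\sigma^2(t))$. Hence $\ell(t)\le N^{\beta+\epsilon}$.

For the lower bound on $\ell(t)$, fix a small $\mu$ again. Corollary \ref{co:free}(i), \eqref{lower}, and (ii) imply that $r\ge N^{\beta-C\mu}$ for all large $N$. Let $|x|\le r$. We have $\E|h_t(x)-h_t(0)|\le CD$ by Corollary \ref{co:free}(ii), and $h_t(x)-h_t(0)\prec N^{G(a)}$ by Lemma \ref{lem:G}(ii). With \eqref{small}, these give
\[
\E|h_t(x)-h_t(0)|^2\le DN^{G(a)+o(1)}\le N^{2G(a)-\mu+o(1)}<\sigma^2(t).
\]
This says that $\Cov(h_t(0),h_t(x))>\frac12\sigma^2(t)$. So $\ell(t)\ge r\ge N^{\beta-C\mu}$, and (iii) follows because $\mu$ is arbitrary.
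\end{proof}

\subsection{Conclusion of the proof}

By Lemma \ref{lem:crude}(g) and \eqref{lower}, for all values of the parameters,
\begin{equation}\label{apriori}
\sigma(t)\ge t^{H-\alpha/2-o(1)}\qquad\text{as }t\to\infty .
\end{equation}

Now suppose that $\alpha<2\theta$. Then we can choose $\kappa$ with $\frac12<\kappa<H-\alpha/2$. Let $\mathcal N$ be any sequence that tends to infinity, and let $a$ maximize the continuous function $b\mapsto G(b)-\kappa b$ on $[0,1]$. By \eqref{apriori} and Lemma \ref{lem:G}(ii), $G(1)>\kappa$. Since $G(0)=0$, it follows that $a>0$, and so $a$ is a $\kappa$-record.

Apply Proposition \ref{pr:record}(i) with $t'=N$, and then \eqref{lower}. This gives
\[
G(1)\ge H-\frac\alpha2(\beta+1-a)=G(a)+\left(H-\frac\alpha2\right)(1-a).
\]
If $a<1$, this contradicts the maximality of $a$. Therefore $a=1$.

Proposition \ref{pr:record} now supplies a subsequence along which
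\[
\sigma(N)=N^{G(1)+o(1)},\qquad\ell(N)=N^{\beta+o(1)},\qquad B_N^*\prec N^\beta,\qquad 2G(1)+\alpha\beta=2H .
\]
Along it, \eqref{main} holds. Part (i) of the theorem follows from Lemma \ref{lem:G}(ii). The upper bound in (ii) is displayed above. The lower bound in (ii) follows from \eqref{lower}, since for small $\epsilon>0$,
\[
\P\{B^*_N\le N^{-\epsilon}\ell(N)\}\le C\sigma(N)N^{-H}\left(N^{-\epsilon}\ell(N)\right)^{\alpha/2}=N^{-\alpha\epsilon/2+o(1)}.
\]
Part (iii) follows from $\beta\ge G(1)$ and from \eqref{apriori}, which gives $\beta\le1$.

We have shown that every sequence of times tending to infinity has a subsequence along which all the assertions hold. They therefore hold as $t\to\infty$. \qed

\section{Proof of Theorem \ref{th:2}}

Take $R=L(t)$ in \eqref{lower} to obtain $\sigma^2(t)L^\alpha(t)\ge ct^{2H}$. In particular,
\begin{equation}\label{easy}
2\chi+\alpha\xi\ge2H .
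\end{equation}
The lower bound in \eqref{bounds} follows from \eqref{apriori}. If $\chi\le\frac12$, nothing remains to be proved.

Suppose that $\chi>\frac12$, and choose $\mathcal N$ so that $\sigma(N)=N^{\chi+o(1)}$. Then $\chi\le G(1)\le1$. Fix $\kappa\in(\frac12,\chi)$, and let $a$ maximize $G(b)-\kappa b$ on $[0,1]$. The maximum is positive, so $a$ is a $\kappa$-record and $G(a)>\kappa a$.

Apply Proposition \ref{pr:record}. The inequality $\beta\ge G(a)$ says that $G(a)/a\le2H/(2+\alpha)$. Hence $\kappa<2H/(2+\alpha)$, and letting $\kappa\uparrow\chi$ completes the proof of \eqref{bounds}.

Part (i) of the proposition gives $L(t)\le t^{\beta/a+o(1)}$ along a sequence of times that tends to infinity. Thus
\begin{equation}\label{squeeze}
\xi\le\frac\beta a\le\frac{2(H-\kappa)}{\alpha}.
\end{equation}
Let $\kappa\uparrow\chi$ and use \eqref{easy} to obtain \eqref{identity}.

Finally, suppose that $\log\ell(t)/\log t$ converges. By part (iii) of the proposition, its limit equals $\beta/a$ for every choice of $\kappa$. As $\kappa\uparrow\chi$, the right-hand side of \eqref{squeeze} tends to $\xi$, by \eqref{identity}. So the limit is $\xi$. \qed

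\end{document}
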